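# Smooth Fueter maps develop non-removable singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that smooth Fueter maps into any hyperkähler K3 surface can converge, without loss of energy, to a Fueter map with a non-removable point singularity. The same holds for the Eguchi–Hanson space, and locally for every Hamiltonian perturbation of the equation. At the singular point the tangent map is constant and the energy concentrates on a line. This answers a question of Rzemieniecki positively and a question of Bellettini and Tian negatively. A second, explicit example shows that singularities also form in a complete target containing no holomorphic spheres.

## 1. Introduction

Let $(X,g,I,J,K)$ be a hyperkähler manifold of dimension $4n$. We also write $I_1,I_2,I_3$ for $I,J,K$. A map $u$ from a domain in $\mathbb R^3$ to $X$ is a *Fueter map* if $\sum I_a\partial_au=0$. The Floer theories proposed by Hohloch–Noetzel–Salamon [HNS], Doan–Rezchikov [DR] and Asselle–Brilleslijper [AB] count such maps, and so depend on compactness.

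### Previous results

Walpuski [Wa] proved that a sequence of solutions with bounded energy and values in a compact set subconverges smoothly outside $\Gamma\cup\operatorname{sing}(u)$. Holomorphic spheres bubble off along $\Gamma$, and
$$\operatorname{sing}(u)=\Big\{x:\limsup_{\rho\to0}\frac1\rho\int_{B_\rho(x)}|du|^2>0\Big\}$$
is the set of non-removable singularities of the limit. Bellettini and Tian [BT] proved the energy identity along $\Gamma$. Rzemieniecki [Rz] showed that bubbling has infinite codimension, provided the limit has no singularities and the bubbles attach to it.

Much less is known about $\operatorname{sing}(u)$. It is empty for flat targets [HNS] and for the Atiyah–Hitchin manifold [Es]. Under smallness assumptions it is empty for disc cotangent bundles of compact complex hyperbolic manifolds [AB]. Singular homogeneous solutions were found by Chen–Li [CL], Foscolo [Fo] and Foscolo–Trinca [FT]. Their links are homologically nontrivial, so they are not strong limits of smooth maps.

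To my knowledge, no limit of smooth Fueter maps in dimension three was known to have a non-removable singularity. Two questions were posed explicitly.

1. Is there a Fueter map on a punctured ball whose tangent map is *pure bubbling*, meaning that its rescalings converge to a constant while their energy concentrates on rays? Rzemieniecki [Rz, §1] calls this problem "of fundamental importance".
2. Does the singular set of a triholomorphic map that is strongly approximable by smooth maps have codimension at least four [BT, §1]?

### New results

Use coordinates $x=(t,x_1,x_2)=(t,z)$ with $z=x_1-ix_2$. After multiplying by $-I$ and renaming the coordinates, the Fueter operator becomes
$$\mathcal F(u)=\partial_tu+J\partial_1u+K\partial_2u=\partial_tu+J\bar\partial u,\qquad \bar\partial=\partial_1-I\partial_2 .$$
We consider any equation
$$\mathcal F(u)=\mathfrak p(x,u)+\mathfrak q(x,u)\,du,\qquad \mathfrak q(0,\cdot)=0,\tag{1}$$
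with $\mathfrak p,\mathfrak q$ smooth. This is the local form of the perturbed equation for Fueter sections in [Wa], and of the Floer equation in [AB].

Call a nonconstant $I$-holomorphic map $v:\mathbb{CP}^1\to X$ *standard* if
$$v^*TX\cong\mathcal O(2)\oplus\mathcal O^{2n-2}\oplus\mathcal O(-2).$$
When $n=1$, every embedded holomorphic sphere is standard, because its normal bundle is $\mathcal O(-2)$ and $H^1(\mathcal O(4))=0$.

**Theorem A.** *Let $v$ be a standard sphere and $\mathcal U$ a compact neighbourhood of its image. For every equation (1) there are a ball $B$ about $0$, smooth solutions $u_k:B\to\mathcal U$, and a smooth solution $u:B\setminus\{0\}\to\mathcal U$ with the following properties.*

1. *$u_k\to u$ in $C^\infty_{\rm loc}(B\setminus\{0\})$ and strongly in $W^{1,2}(B)$.*
2. *As $\rho\to0$, the maps $u(\rho\,\cdot)$ converge to a constant in $C^\infty_{\rm loc}(\{z\ne0\})$, and*
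$$|d(u(\rho\,\cdot))|^2dx\ \rightharpoonup\ 2\operatorname{Area}(v)\,\mathcal H^1|_{\{z=0\}}.$$

*In particular $\Gamma=\emptyset$ and $\operatorname{sing}(u)=\{0\}$.*

This answers Question 1. It applies to the zero section of $T^*\mathbb{CP}^1$, so confinement to a thin disc bundle does not by itself give local compactness for the equation of [AB].

**Corollary B.** *Let $X$ be a K3 surface with any hyperkähler metric.*

1. *There is a triholomorphic map from a ball in $\mathbb H$ to $X$ which is a strong $W^{1,2}$ limit of smooth triholomorphic maps and is singular along a line segment. So the answer to Question 2 is no.*
2. *Let $Y$ be any closed 3-manifold with a frame $(e_a)$. There are Hamiltonians $H_k\to H$ in $C^\infty(Y\times X)$ and smooth solutions of $\sum I_a\,du_k(e_a)=\nabla H_k(\cdot,u_k)$ that converge strongly in $W^{1,2}$ to a solution with exactly one non-removable singularity. For the target $X\times T^4$, the Hamiltonian can be taken independent of $k$.*

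Excluding holomorphic spheres does not remove the problem.

**Theorem C.** *There is a complete hyperkähler 8-manifold $X$ with exact Kähler forms, and with an isometric $SO(3)$-action rotating them, such that the following hold.*

1. *There is a smooth Fueter map $u:\mathbb R^3\to X$ with precompact image whose rescalings $u(k\,\cdot)$ converge strongly in $W^{1,2}_{\rm loc}$ to a nonconstant homogeneous Fueter map.*
2. *Over the round $S^3$, the bundle $\operatorname{Fr}(S^3)\times_{SO(3)}X$ has a family of smooth unperturbed Fueter sections, with values in a fixed compact set, that converges strongly in $W^{1,2}$ to a section with two non-removable singularities.*

### The mechanism

The map $v(z/\lambda(t))$ fails to be Fueter by an error of size $\dot\lambda/z$. A displacement normal to the sphere, of size $|\dot\lambda|\log|z/\lambda|$, cancels this error. Suppose that $\lambda\approx\sigma t$ at distance $r$ from the origin, with $\sigma$ slowly varying. Averaging the equation over spheres then gives $d\sigma/d\log r\approx\sigma/\log(1/|\sigma|)$, so
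$$|\sigma|\approx\exp\big(-\sqrt{2\log(1/r)}\big).$$
The approximation therefore improves as $r\to0$. The singularity sits where $\lambda$ crosses zero, and moving the path $\lambda$ off zero in $\mathbb C$ smooths it.

Logarithmic modulation of a bubble is familiar from the harmonic map flow [DPW]. The singularity resembles the degree-zero singularities of Hardt–Lin–Poon [HLP].

A path in $\mathbb C$ meets zero in codimension one. This suggests that the singularity occurs in generic one-parameter families on closed manifolds, but I do not prove that here.

Sections 2–5 prove Theorem A. Throughout we use elliptic regularity in the following form: $W^{1,p}$ solutions with $p>3$ are smooth, and local $W^{1,p}$ bounds give local $C^\infty$ bounds.

## 2. The sphere

Complex scalars act on $TX$ through $I$. Thus $J$ is antilinear and $\bar\partial=2\partial_{\bar z}$. On sections, $\bar\partial$ is defined by the Levi-Civita connection.

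Let $\zeta$ be an affine coordinate on $\mathbb{CP}^1$ and let $E=v^*TX$. The splitting type forces $v$ to be an immersion. Put
$$\mathbb V=T_{v(\infty)}X,\qquad e=-\lim_{\zeta\to\infty}\zeta^2v'(\zeta),\qquad P=(\mathbb C\,Je)^\perp\subset\mathbb V,$$
and scale $\zeta$ so that $|e|=1$. Over $\{\zeta\ne0\}$ we identify $E$ with $\mathbb V$ by parallel transport along rays from $\infty$. This preserves $g,I,J,K$. The connection form is $O(|\zeta|^{-3}|d\zeta|)$ near $\infty$.

**Lemma 1.**

(a) *There is a complex linear map $q\mapsto s_q$ from $P$ to $H^0(E)$ with $s_q(\infty)=q$. The holomorphic sections of $E|_{\mathbb C}$ in $L^2(\mathbb C)$ are the multiples of $v'$.*

(b) *After a translation of $\zeta$, there is a smooth section $\Pi$ of $E|_{\mathbb C}$ with $J\bar\partial\Pi=\zeta v'$. For some $\pi_0\in\mathbb V$ and all $|\zeta|\ge1$,*
$$\Pi=\log|\zeta|\,Je+\pi_0+\Pi_1,\qquad |\Pi_1|+|\zeta||\nabla\Pi_1|\le C|\zeta|^{-1/2}.$$

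*Proof.* (a) Let $\Omega=g(J\cdot,\cdot)+ig(K\cdot,\cdot)$. For $s\in H^0(E)$, the holomorphic 1-form $\Omega(dv,s)$ on $\mathbb{CP}^1$ vanishes, so $s(\infty)\in P$. Evaluation at $\infty$ has rank $2n-1=\dim_{\mathbb C}P$, so it is onto $P$. A holomorphic section in $L^2(\mathbb C)$ vanishes twice at $\infty$, and $h^0(E(-2))=1$.

(b) Let $\Pi_0$ be a smooth section over $\mathbb C$ equal to $\log|\zeta|Je$ near $\infty$. The coefficient of the form $(-J(\zeta v')-\bar\partial\Pi_0)\,d\bar\zeta$ is $O(|\zeta|^{-2})$, so this form is bounded on $\mathbb{CP}^1$.

The space $H^1(E)\cong\mathbb C$ is spanned by $Jv'\,d\bar\zeta$, since its Serre pairing with $\Omega(dv,\cdot)$ is a nonzero multiple of the area. Translating $\zeta$ changes $\zeta v'$ by an arbitrary multiple of $v'$, so we can make our form $\bar\partial$-exact. It then has a primitive in $W^{1,4}(\mathbb{CP}^1)\subset C^{1/2}$, which we add to $\Pi_0$. Interior estimates give the gradient bound. ∎

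## 3. The ansatz and the norms

We choose $M$ large, then $\Lambda_1$ large depending on $M$, then a small radius $\rho_1$. The integer $N\geq1$ is arbitrary.

Constants $C$ depend only on $X$, $v$ and equation (1). Constants $C_M$ may also depend on $M$. We write $o(1)$ for quantities tending to $0$ as $\Lambda_1\to\infty$ with $M$ fixed. **All estimates are uniform in $N$ and in the functions $\theta,\phi$ below.**

We work on $\mathbb B=\{|x|\le2^N\}$, which is the union of $A_0=\{|x|\le1\}$ and the annuli $A_j=\{2^{j-1}\le|x|\le2^j\}$. Put
$$r=(1+|x|^2)^{1/2},\qquad\tau=\log r\in[0,T],\qquad f^\flat(t,z)=f(t,0).$$
Functions of $\tau$ or of $t$ are regarded as functions on $\mathbb B$.

Let $\theta(\tau)$ and $\phi(t)$ be measurable complex functions with
$$|\theta-1|\le10^{-2},\qquad|\phi|\le10^{-2}.\tag{2}$$
Define
$$\Lambda=\Big(\Lambda_1^2+2\int_\tau^T\operatorname{Re}\theta\Big)^{1/2},\qquad \sigma=\exp\Big(-\Lambda_1-\int_\tau^T\frac\theta\Lambda\Big),\qquad \lambda(t)=i\sigma(0)+\int_0^t\sigma^\flat(1+\phi).$$
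With primes denoting $d/d\tau$,
$$\varepsilon:=|\sigma|=e^{-\Lambda},\qquad\sigma'=\theta\sigma/\Lambda,\qquad\Lambda'=-\operatorname{Re}\theta/\Lambda.\tag{3}$$
So $\varepsilon$ increases with $r$, by a factor of at most $2^{2/\Lambda_1}$ across each $A_j$. Write $\varepsilon_j=\max_{A_j}\varepsilon$.

For $|s|\le|t|$, (3) gives
$$|\sigma^\flat(s)-\sigma^\flat(t)|\le2\Lambda_1^{-1}\varepsilon^\flat(t)\log\big(r^\flat(t)/r^\flat(s)\big).$$
Integrating, we get $|\lambda-(t+i)\sigma^\flat|\le\frac1{10}(\varepsilon r)^\flat$. Hence $|\lambda|\asymp(\varepsilon r)^\flat$, and $\lambda$ never vanishes. Also $|\dot\lambda|\le2\varepsilon^\flat$. On the region $\{|z|\le r/2\}$ we have $r\asymp r^\flat$ and $|\lambda|\asymp\varepsilon r$.

With $\zeta=z/\lambda(t)$, set
$$U=v(\zeta),\qquad S=-\lambda^{-1}\zeta v'(\zeta),\qquad\nu=|z|+\varepsilon r\asymp|z|+|\lambda|.$$
Then
$$\mathcal F(U)=\partial_tU=\dot\lambda S,\qquad|S|+|dU|\le C/\nu,\qquad|\partial_tU|\le C\varepsilon/\nu.\tag{4}$$
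Off the axis $\{z=0\}$ we identify $U^*TX$ with $\mathbb V$ as in Section 2.

For a positive function $a$ define
$$\|F\|_a=\max_j2^{j/2}\|F/a\|_{L^6(A_j)},\qquad\|F\|=\|F\|_\varepsilon.$$
Let $m=\log(r/|z|)\ge0$. Every positive power of $m$ has bounded mean on the sets $A_j$. Direct integration gives
$$\|(1+m^2)/r\|_1\le C,\qquad\|1/\nu\|_{\varepsilon^{-2/3}}\le C.\tag{5}$$

The normal displacement grows logarithmically with the distance from the axis. We record this in the weight
$$w=\frac{M+\ell}{M+\Lambda},\qquad\ell=\max(\Lambda-m,0).$$
Considering $m\le\Lambda/2$ and $m\ge\Lambda/2$ separately, we find
$$M/(2\Lambda)\le w\le1,\qquad|w^{\pm1}-1|\le C(1+m^2)/\Lambda.\tag{6}$$
The *core* is the set $\{\ell\le M^2\}=\{|z|\le e^{M^2}\varepsilon r\}$.

Write a function $\psi:\mathbb B\to\mathbb V$ as $\psi=q+pJe$, with $q\in P$ and $p\in\mathbb C$. Put $W(q+pJe)=q+wpJe$ and
$$[\psi]=\|Wd\psi\|+\sup\frac{|p|}{\varepsilon}+\sup\frac{|q|}{\Lambda\varepsilon}.$$

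We need two inequalities:
$$\operatorname{osc}_{A_j}\psi\le C\varepsilon_j\|Wd\psi\|,\tag{7}$$
$$\|(f-f^\flat)/z\|\le C\|df\|.\tag{8}$$
For (7), use Morrey's inequality in $W^{1,4}$ and Hölder's inequality. The mean of $w^{-12}$ on $A_j$ is bounded by (6).

For (8) on $\{|z|\le r/2\}$, apply Hardy's inequality
$$\int_0^R|f(s)-f(0)|^6s^{-5}ds\le C\int_0^R|f'(s)|^6s\,ds$$
on rays perpendicular to the axis. On $\{|z|\ge r/2\}$, summing (7) gives $|f-f^\flat|\le C\varepsilon(1+\log(r/r^\flat))\|df\|$. The sixth power of this logarithm has bounded mean on $A_j$.

## 4. The linear problem

For a 1-form $\eta$ with values in $\mathbb V$ or $U^*TX$, let $c(\eta)=\eta_t+J\eta_1+K\eta_2$. Define
$$D\psi=c(d\psi),\quad D_W\psi=c(Wd\psi),\quad D_U\xi=c(\nabla\xi),\quad Z\beta=c\big(\overline{\sigma\beta}\,Je\,d\tau\big).$$
Here $\beta$ is a complex function of $\tau$. It will be absorbed into $\theta$.

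### 4.1 The outer problem

**Lemma 2.** *For each $F\in L^6(\mathbb B,\mathbb V)$ there are $\psi\in W^{1,6}$ and $\beta\in L^\infty$ with*
$$[\psi]+\sup|\beta|\le C\|F\|,\qquad\|D_W\psi+Z\beta-F\|\le CM^{-1}\|F\|.$$

*Proof.* Extend $F$ by zero. Let $G$ be the fundamental solution of $D$ that is homogeneous of degree $-2$. Let $\psi_0=q_0+p_0Je$ have the $P$-component of $G*F$ and the $Je$-component of $G*(F/w)$. Then
$$|Wd\psi_0-d(G*F)|(x)\le C\int_{\mathbb B}\Big|\frac{w(x)}{w(x')}-1\Big|\frac{|F(x')|}{|x-x'|^3}\,dx'.\tag{9}$$
Let $x\in A_j$ and $x'\in A_i$.

*Distant annuli, $|i-j|\ge2$.* Here $|x-x'|\asymp2^{\max(i,j)}$. We have
$$\int_{A_i}(1+m^2)|F|\le C2^{2i}\varepsilon_i\|F\|,\qquad\sum_i2^{2i-3\max(i,j)}\varepsilon_i\le C2^{-j}\varepsilon_j.$$
By (5) and (6), this part of (9) has norm at most $C\Lambda_1^{-1}\|F\|$. The same sum, together with the Calderón–Zygmund inequality for the neighbouring annuli, gives $\|d(G*F)\|\le C\|F\|$.

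*Neighbouring annuli, $|i-j|\le1$.* Let $z_+$ and $z_-$ be the larger and the smaller of $|z|$ and $|z'|$. From the definition of $w$,
$$|\log w(x)-\log w(x')|\le M^{-1}\big(\log(z_+/z_-)+2|\tau(x)-\tau(x')|\big).$$
We have $|\tau(x)-\tau(x')|\le C\min(1,|x-x'|/z_+)$, and $\log s\le(1-1/s)(1+\log s)$ for $s\geq1$. So for $M\ge12$,
$$\Big|\frac{w(x)}{w(x')}-1\Big|\le\frac CM\,\frac{|x-x'|}{z_+}\Big(\frac{z_+}{z_-}\Big)^{1/6}.$$
Young's inequality in $t$ reduces this part of (9) to $C/M$ times the operator on $\mathbb C$ with the symmetric kernel
$$k(z,z')=\frac{(z_+/z_-)^{1/6}}{z_+|z-z'|}.$$
For $1/6<\gamma<11/6$ we have $\int k(z,z')|z'|^{-\gamma}dz'=C_\gamma|z|^{-\gamma}$. Schur's test with the function $|z|^{-1/4}$ therefore shows that the operator is bounded on $L^6(\mathbb C)$.

We conclude that
$$\|Wd\psi_0\|\le C\|F\|,\qquad \|D_W\psi_0-F\|\le CM^{-1}\|F\|.$$

Subtract a constant so that $\psi_0(0)=0$. Since $(\Lambda\varepsilon)'\ge\varepsilon/2$, summing (7) gives $|q_0|\le C\Lambda\varepsilon\|F\|$. By (7) there is also a piecewise linear function $h(\tau)$ with $|p_0-h|+|h'|\le C\varepsilon\|F\|$. Put $\psi=\psi_0-hJe$ and $\overline{\sigma\beta}=h'$. Then
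$$D_W\psi+Z\beta=D_W\psi_0+(1-w)Z\beta,$$
and the last term has norm $o(1)\|F\|$ by (5) and (6). ∎

### 4.2 Extending outer solutions into the core

Let $\chi$ be a fixed smooth cutoff function of $|z|/r$, equal to $1$ for $|z|\le r/4$ and to $0$ for $|z|\ge r/2$. Define a section of $U^*TX$ by
$$\hat\Pi=\chi\,\Pi(\zeta)+(1-\chi)\Lambda Je.$$
On the support of $\chi$ we have $\log|\zeta|=\Lambda-m+O(1)$ and $|\dot\lambda/\lambda|\le C/r$. On the support of $1-\chi$, the connection form is $O(\varepsilon^2/r)$ and $S=O(1/r)$. So Lemma 1 gives
$$|\hat\Pi-\ell Je|\le C,\qquad|\nabla\hat\Pi|\le C/\nu,\qquad|\nabla_t\hat\Pi|+|J\bar\partial\hat\Pi+S|\le C/r.\tag{10}$$

For $\psi=q+pJe$ define
$$\hat\psi=s_q(\zeta)+\frac p\Lambda\hat\Pi,\qquad\mu_\psi=\frac{\bar p}\Lambda,\qquad\mathcal A\psi=D_U\hat\psi+\mu_\psi^\flat S.$$
The section $\hat\psi$ is defined across the axis. In view of (4), the term $\mu_\psi^\flat S$ represents a contribution $\mu_\psi^\flat$ to $\dot\lambda$.

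**Lemma 3.**

(a) *If $[\psi]\le1$, then $|\hat\psi|\le C\Lambda\varepsilon$ and $\|\nabla\hat\psi\|_{\Lambda\varepsilon^{1/3}}\le C$. Moreover*
$$|\mathcal A\psi-D_W\psi|\le\frac{CM}{M+\ell}|Wd\psi|+f\qquad\text{with }\|f\|\le C/M.$$

(b) *There is $\psi_1$ with $[\psi_1]\le C$ such that $\psi_*=\Lambda\bar\sigma Je-\psi_1$ satisfies*
$$\|\mathcal A\psi_*-Z(\theta-1)\|\le C/M.$$

*Proof.* (a) The sections $s_q$ are holomorphic and $J$ is antilinear. So (4) and (10) give
$$\mathcal A\psi=c\Big(s_{dq}+\frac{dp}\Lambda\hat\Pi\Big)+(\mu_\psi^\flat-\mu_\psi)S+O\Big(\frac{|p|}{\Lambda r}+\frac{\varepsilon|q|}\nu\Big).$$
For the first term, use
$$|s_q-q|\le Ce^{-\ell}|q|\le\frac{CM}{M+\ell}|q|,\qquad\Big|\frac{\hat\Pi}\Lambda-wJe\Big|\le\frac{C+M}\Lambda\le\frac{CM}{M+\ell}\,w.$$
By (8) and (6), the second term has norm at most $C\|d\mu_\psi\|\le C/M$. By (5), the last term has norm at most $C\Lambda_1^{-1}+C\sup\Lambda\varepsilon^{1/3}=o(1)$.

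The bounds on $\hat\psi$ follow from (10), (5) and the pointwise estimate $|\nabla\hat\psi|\le C|Wd\psi|+C\Lambda\varepsilon/\nu$.

(b) Put
$$b=\chi\big(\pi_0+\log(\varepsilon r/|\lambda|)Je\big)+(1-\chi)\,m\,Je,\qquad\psi_1=\bar\sigma b.$$
Then $|b|+r|db|\le C$, so $[\psi_1]\le C$ and $|d\psi_1|\le C\varepsilon/r$. By (6), $M/(M+\ell)\le CM(1+m^2)/\Lambda$. Hence (a), (5) and (6) give $\|\mathcal A\psi_1-D\psi_1\|\le C/M$.

By (8), $\|(\sigma-\sigma^\flat)S\|=o(1)$. It therefore suffices to show that
$$\mathcal E=D_U(\bar\sigma\hat\Pi)+\sigma S-D\psi_1-Z(\theta-1)$$
has norm $o(1)$. By (10), $|\mathcal E|\le C\varepsilon/r$ everywhere. So the thin region $\{|z|\le\varepsilon^{1/10}r\}$ contributes $o(1)$.

Outside that region $|\zeta|^{-1}\le C\varepsilon^{9/10}$, and
$$\hat\Pi=(\Lambda-m)Je+b+\chi\Pi_1(\zeta).$$
There $d(\chi\Pi_1)$, $S-e/z$, and $\Lambda$ times the connection form are all $O(\varepsilon^{1/3}/r)$. Thus
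$$\mathcal E=D\big(\bar\sigma(\Lambda-m)Je\big)+\frac{\sigma e}z-Z(\theta-1)+O(\varepsilon^{4/3}/r).$$
By (3),
$$d\big(\bar\sigma(\Lambda-m)\big)=\bar\sigma\Big(\bar\theta-1+\Lambda'-\frac{\bar\theta m}\Lambda\Big)d\tau+\bar\sigma\,d\log|z|.$$
Also $c(\bar\sigma Je\,d\log|z|)=J(\bar\sigma Je/\bar z)=-\sigma e/z$. The leading terms cancel, leaving $|\mathcal E|\le C\varepsilon(1+m)/(\Lambda r)$. Now apply (5). ∎

### 4.3 The core problem

**Lemma 4.** *For each $F\in L^6$ supported in the core, there are $\xi\in W^{1,6}(\mathbb B,U^*TX)$ and a complex $C^1$ function $\alpha(t)$ with*
$$\|D_U\xi-\alpha\,\partial_zU-F\|\le CM^{-1}\|F\|$$
*and*
$$\|\nabla\xi\|+\sup\frac{|\xi|}{\varepsilon^{3/2}}+\sup\frac{|\alpha|+|\lambda\dot\alpha|}{(\varepsilon^\flat)^{3/2}}\le C_M\|F\|.\tag{11}$$

*Proof. The model.* Let $U_0(t,z)=v(\omega z)$ on $\mathbb R\times\mathbb C$, with $|\omega|=1$. Write $D_0=D_{U_0}=\partial_t+D_\perp$. The operator $D_\perp=J\bar\partial$ is self-adjoint on $L^2(\mathbb C)$, and
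$$\Delta:=D_0D_0^*=-\partial_t^2+D_\perp^2.$$
For different $\omega$ the operators $\Delta$ are conjugate by rotations, so the constants below do not depend on $\omega$. By Lemma 1, $\ker D_\perp=\mathbb C\,\partial_zU_0$. Let $\mathsf P$ be the orthogonal projection onto this kernel.

Choose $R_0=R_0(M)$ so that the core lies in $\{|z|\le R_0|\lambda|/2\}$. The operator $D_\perp^2$ is $\nabla^*\nabla$ plus a bounded term, so its heat kernel is bounded by $e^{Cs}$ times the Euclidean one. Hence $e^{-D_\perp^2}$ is compact from $L^6(\{|z|\le R_0\})$ to $L^2(\mathbb C)$, and bounded from $L^2(\mathbb C)$ to $L^6(\mathbb C)$.

By the spectral theorem, $e^{-sD_\perp^2}\to\mathsf P$ strongly on $L^2$. Therefore
$$e^{-sD_\perp^2}-\mathsf P=e^{-D_\perp^2}\big(e^{-(s-2)D_\perp^2}-\mathsf P\big)e^{-D_\perp^2}$$
tends to zero in operator norm from $L^6(\{|z|\le R_0\})$ to $L^6(\mathbb C)$. Fix $s=s(M)$ so that this norm is at most $1/M$.

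For $F$ supported in $\{|z|\le R_0\}$, put
$$\xi=D_0^*\int_0^se^{-s'\Delta}F\,ds',\qquad\alpha\,\partial_zU_0=-e^{s\partial_t^2}\mathsf PF.$$
Then
$$D_0\xi-\alpha\,\partial_zU_0-F=-e^{s\partial_t^2}\big(e^{-sD_\perp^2}-\mathsf P\big)F,$$
which has $L^6$ norm at most $\|F\|_{L^6}/M$. The $L^6$ elliptic estimate for $\Delta$ and the smoothing in $t$ give $\|\xi\|_{W^{1,6}}+\|\alpha\|_{W^{2,6}}\le C_M\|F\|_{L^6}$.

Suppose in addition that $F$ is supported in $\{|t|\le R\}$, where $R\ge R_0$. Let $\kappa$ be a cutoff equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Multiply $\xi$ by $\kappa(t/R)\kappa(|z|/R)$ and $\alpha$ by $\kappa(t/R)$. Since $|\partial_zU_0|\le C|z|^{-2}$, the additional error is at most $C_MR^{-1}\|F\|_{L^6}$. Fix $R=R(M)$ with $C_M/R\le1/M$.

*Transplanting.* Cut the axis into consecutive intervals $[t_i,t_i+R\lambda_i]$, where $\lambda_i=|\lambda(t_i)|$, and split $F=\sum F_i$ accordingly. Translate by $t_i$ and rescale lengths by $\lambda_i^{-1}$. Then $U$ becomes $v(z/\tilde\lambda(t))$, where $\tilde\lambda$ is $o(1)$-close in Lipschitz norm on $\{|t|\le2R\}$ to a constant of modulus one.

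On the box $\{|t|,|z|\le2R\}$, parallel transport identifies $D_U$ with $D_0$ up to a zeroth-order term of size $o(1)$. It identifies $\partial_zU$ with $\partial_zU_0$ up to $o(1)$. For $|z|\ge2R$ only the term $|\alpha\,\partial_zU|\le C|\alpha||z|^{-2}$ remains, as in the model. So the model solution, restricted to $\mathbb B$, solves the equation for $F_i$ with relative $L^6$ error at most $C/M$.

The rescaled right-hand side has $L^6$ norm
$$\lambda_i^{1/2}\|F_i\|_{L^6}\le C\varepsilon^\flat(t_i)^{3/2}\|F\|.$$
Sobolev embedding then gives the supremum bounds in (11) for each piece.

Now sum over $i$. The $t$-supports have overlap bounded by an absolute constant, so sixth powers of $L^6$ norms add up to a constant factor. This proves the estimates on $\{|z|\le r/2\}$, where $r\asymp r^\flat$. Elsewhere $\xi=0$ and $|\alpha\,\partial_zU|\le C_M\varepsilon^{5/2}r^{-1}\|F\|$, which contributes $o(1)\|F\|$. ∎

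**Proposition 5.** *For every $F\in L^6(\mathbb B,U^*TX)$, the equation*
$$\mathcal A\psi+D_U\xi-\alpha\,\partial_zU+Z\beta=F$$
*has a solution satisfying $[\psi]+\sup|\beta|\le C\|F\|$ and (11).*

*Proof.* Take $\psi,\beta$ from Lemma 2. By Lemma 3(a), the remainder $F-\mathcal A\psi-Z\beta$ has norm at most $C\|F\|$ on the core and at most $CM^{-1}\|F\|$ outside it. Apply Lemma 4 to its core part. The total remainder then has norm at most $CM^{-1}\|F\|\le\frac12\|F\|$. Repeat the construction on the remainder and sum the geometric series. ∎

## 5. Proof of Theorem A

### 5.1 The nonlinear equation

Let $\varepsilon_*$ be the function $\varepsilon$ for $\theta\equiv1$. By (2),
$$\varepsilon_*^{1.01}\le\varepsilon\le\varepsilon_*^{0.99}.\tag{12}$$
Embed a neighbourhood of the sphere isometrically in a Euclidean space $\mathbb E$. Let $\mathcal K$ be the set of quadruples $(\theta,\phi,\alpha,\Xi)$ such that (2) holds, $\alpha(t)$ is a complex Lipschitz function, $\Xi\in W^{1,6}(\mathbb B,\mathbb E)$, and
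$$|\alpha|\le(\varepsilon_*^\flat)^{7/5},\qquad|\dot\alpha|\le1,\qquad|\Xi|\le\varepsilon_*^{9/10},\qquad\|d\Xi\|_{\varepsilon_*^{1/5}}\le1.$$
Give $\theta,\phi$ the weak-* topology and $\alpha,\Xi$ the uniform topology. Then $\mathcal K$ is nonempty, convex, compact and metrizable.

For a point of $\mathcal K$, let $\eta$ be the orthogonal projection of $\Xi$ to $U^*TX$. By (4), (5) and (12), $\|\nabla\eta\|_{\varepsilon_*^{1/5}}\le C$. Define
$$V=\exp_U\eta,\qquad\delta=2^{-N}\rho_1,\qquad\Phi(t,z)=\delta\Big(t,\ z+\int_0^t\alpha\Big).$$
For large $\Lambda_1$, the map $V$ takes values in $\mathcal U$ and $\Phi(\mathbb B)\supset B_{\rho_1/2}$. We want $V\circ\Phi^{-1}$ to solve (1).

Identify $V^*TX$ with $U^*TX$ by parallel transport, which preserves $I,J,K$. The Jacobi equation gives
$$|dV-dU-\nabla\eta|\le C|\eta|^2(|dU|+|\nabla\eta|).\tag{13}$$
Equation (1) for $V\circ\Phi^{-1}$, multiplied by $\delta$, therefore reads
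$$\sigma^\flat(1+\phi)S+D_U\eta-\alpha\,\partial_zU+\mathcal N=0.\tag{14}$$
Here $\mathcal N$ collects all remaining terms and satisfies
$$|\mathcal N|\le C(|\eta|^2+\delta r)(|dU|+|\nabla\eta|)+C|\alpha||\nabla\eta|+C\delta.$$
The function $r\varepsilon^{-5/3}$ increases with $r$. So (5) and (12) give
$$\|\mathcal N\|\le C\sup\big(\varepsilon_*^{9/5}\varepsilon^{-5/3}+\varepsilon_*^{8/5}\varepsilon^{-1}+\delta r\varepsilon^{-5/3}\big)\le Ce^{-\Lambda_1/10}+C\rho_1e^{5\Lambda_1/3}.$$
We choose $\Lambda_1$, and then $\rho_1$, so that $\|\mathcal N\|\le1/M$.

### 5.2 A fixed point

The Kakutani–Fan–Glicksberg theorem states that a correspondence from a nonempty compact convex subset of a Hausdorff locally convex space to itself, with closed graph and nonempty convex values, has a fixed point.

Assign to $(\theta,\phi,\alpha,\Xi)\in\mathcal K$ the set of all $(\tilde\theta,\tilde\phi,\tilde\alpha,\tilde\Xi)\in\mathcal K$ satisfying
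$$\sigma^\flat(1+\tilde\phi)S+D_U\tilde\eta-\tilde\alpha\,\partial_zU+\mathcal N=Z(\theta-\tilde\theta).\tag{15}$$
Here $\sigma,U,S,Z,\mathcal N$ are built from the first quadruple, and $\tilde\eta$ is the projection of $\tilde\Xi$ to $U^*TX$. Equation (15) is affine in the second quadruple, so the values are convex.

*The graph is closed.* Along a convergent sequence of pairs, $\Lambda,\sigma,\lambda$ converge uniformly and $\lambda$ stays away from zero. The functions $\theta,\tilde\theta,\tilde\phi,\dot\lambda,d\Xi,d\tilde\Xi$ converge weakly. Equation (15) is jointly affine in these six functions, and its coefficients converge locally uniformly off the axis. So it passes to the limit.

*The values are nonempty.* The section
$$F=-\mathcal N-\mathcal A\psi_*+Z(\theta-1)$$
has $\|F\|\le C/M$ by Lemma 3(b). Let $(\psi,\xi,\tilde\alpha,\beta)$ be the solution given by Proposition 5, and put
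$$\tilde\theta=1+\beta,\qquad\sigma^\flat(1+\tilde\phi)=\mu^\flat_{\psi_*+\psi},\qquad\tilde\Xi=\hat\psi_*+\hat\psi+\xi.$$
Then (15) holds. We have $|\tilde\theta-1|\le C/M$, and $|\tilde\phi|\le C/\Lambda_1$ because $[\psi-\psi_1]\le C$. Since $\hat\psi_*=\bar\sigma\hat\Pi-\hat\psi_1$, Lemma 3(a), (10) and (11) give
$$|\tilde\alpha|\le C_M(\varepsilon^\flat)^{3/2},\quad|\dot{\tilde\alpha}|\le C_M(\varepsilon^\flat)^{1/2},\quad|\tilde\Xi|\le C_M\Lambda\varepsilon,\quad\|d\tilde\Xi\|_{\Lambda\varepsilon^{1/3}}\le C_M.$$
The last bound uses $|d\tilde\Xi|\le|\nabla\tilde\Xi|+C|\tilde\Xi||dU|$. By (12), the new quadruple lies in $\mathcal K$ once $M$, and then $\Lambda_1$, are large.

At a fixed point, (15) is (14). For every $N$ we thus obtain a $W^{1,6}$ solution $u_N=V\circ\Phi^{-1}$ of (1) on the same ball $B_{\rho_1/2}$. It is smooth by elliptic regularity.

### 5.3 The limit

Put
$$\epsilon(\rho)=\exp\Big(-\big(\Lambda_1^2+2\log(\rho_1/\rho)\big)^{1/2}\Big).$$
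This function does not depend on $N$ and tends to $0$ with $\rho$. Where $\delta r\le\rho_1$ we have $\varepsilon_*\asymp\epsilon(\delta r)$.

Let $d_zU$ be the part of $dU$ in the $z$-directions. By (4), (5) and (13),
$$\|dV-d_zU\|_{\varepsilon_*^{1/5}}\le C,\qquad\|dV\|_{\varepsilon_*^{-1}}\le C.\tag{16}$$
By the second bound, the $u_N$ are bounded in $W^{1,6}$ on compact subsets of $B_{\rho_1/2}\setminus\{0\}$. So a subsequence converges smoothly there to a solution $u$.

By the first bound and Hölder's inequality, for $\delta\le\rho\le\rho_1/2$,
$$\int_{|x|\le\rho/\delta}|dV-d_zU|^2\le C\,\frac\rho\delta\,\epsilon(\rho)^{2/5}.\tag{17}$$
For each $t$ we have $\int_{\mathbb C}|d_zU|^2=2\operatorname{Area}(v)$. Hence $\int_{B_\rho}|du_N|^2\le C\rho$ for $\delta\le\rho\le\rho_1/4$. No energy concentrates at $0$, so the convergence is strong in $W^{1,2}(B)$, where $B=B_{\rho_1/4}$. This proves part 1.

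For part 2, fix a ball in $\mathbb R^3$ and let $\rho\to0$, with $N$ arbitrary subject to $\delta\le\rho$. On this ball the following hold.

- The map $u_N(\rho\,\cdot)$ is $V(\rho\delta^{-1}\cdot)$ composed with a diffeomorphism that tends to the identity in $C^1$.
- We have $U(\rho\delta^{-1}x)=v(z/\lambda_\rho(t))$, where $0<|\lambda_\rho|\le C\epsilon(\rho)^{0.99}$.
- The distance between $V(\rho\delta^{-1}\cdot)$ and $U(\rho\delta^{-1}\cdot)$ tends to zero uniformly.

The maps $v(z/\lambda_\rho(t))$ converge to $v(\infty)$ off the axis, and their $z$-derivatives tend to zero locally uniformly there. The measures $|d_z\,v(z/\lambda_\rho)|^2dx$ converge to $2\operatorname{Area}(v)\,\mathcal H^1|_{\{z=0\}}$.

By (17), the energy measures of $u_N(\rho\,\cdot)$ have the same limit. By (16), $u_N(\rho\,\cdot)\to v(\infty)$ in $W^{1,6}_{\rm loc}$ off the axis. Both convergences are uniform in $N$, so by part 1 they also hold for $u(\rho\,\cdot)$. Elliptic regularity upgrades the second to $C^\infty_{\rm loc}$. ∎

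## 6. Proof of Corollary B

Choose a class in $H^2(X,\mathbb Z)$ of square $-2$. Rotate $(I,J,K)$ so that the class is orthogonal to $\omega_J$ and $\omega_K$, and hence of type $(1,1)$ for $I$. By Riemann–Roch, the class or its negative is effective. Some irreducible component has negative square, and by adjunction it is a smooth rational curve. So $X$ contains a standard sphere.

For part 1, apply Theorem A with $\mathfrak p=\mathfrak q=0$. A Fueter map extended constantly in a fourth variable is triholomorphic.

For part 2, rotate the frame together with $(I,J,K)$. In suitable coordinates near a point of $Y$, the unperturbed equation has the form (1). Take $u_k\to u$ from Theorem A.

On a sphere about the point, $u$ is uniformly close to $u_k$ and hence null-homotopic. After shrinking the ball, $u$ therefore extends smoothly over the rest of $Y$. Extend $u_k$ by geodesic interpolation to $u$ across an annulus.

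The sections $f_k=\sum I_a\,du_k(e_a)$ vanish on a fixed ball about the point and converge smoothly elsewhere. Let $\kappa$ be a cutoff equal to $1$ near $0$ and supported below the injectivity radius of $X$. Put
$$H_k(x,y)=\kappa\big(\operatorname{dist}(y,u_k(x))\big)\,\big\langle f_k(x),\exp_{u_k(x)}^{-1}y\big\rangle.$$
Then $H_k$ converges in $C^\infty$ to some $H$, and $\nabla H_k(\cdot,u_k)=f_k$.

Finally, choose a convergent sequence $c_k\in T^4$ and bump functions $\kappa_k$ with disjoint supports, such that $\kappa_k=1$ near $c_k$. Pass to a subsequence of $(u_k,H_k)$ for which $H+\sum\kappa_k(H_k-H)$ converges in $C^\infty$. Every map $(u_k,c_k)$ solves the equation for this single Hamiltonian. ∎

## 7. Proof of Theorem C

This section is independent of Sections 2–6.

### The manifold

Let $\mathfrak g=\mathfrak{su}(2)=\operatorname{Im}\mathbb H$. Declare $(e_1,e_2,e_3)=(i,j,k)/2$ to be orthonormal, so that $[e_1,e_2]=e_3$. Consider $\mathfrak g$-valued solutions on $(0,1]$ of Nahm's equations
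$$\frac{dT_a}{ds}+[T_0,T_a]+[T_b,T_c]=0,\qquad(a,b,c)\text{ cyclic},$$
with $T_0$ and $T_a-e_a/s$ analytic on $[0,1]$. Let $\mathcal D$ be their moduli space modulo gauge transformations equal to $1$ at both ends.

We use the following result of Dancer [Da] and Bielawski [Bi]. The space $\mathcal D$ is a complete hyperkähler 8-manifold. Its Kähler forms pull back to the flat $L^2$ forms given by left multiplication on $T_0+T_1i+T_2j+T_3k\in\mathfrak g\otimes\mathbb H$. Gauge transformations at $s=1$ give a free triholomorphic $SU(2)$-action with moment map $-T_a(1)$.

Let $h\in SU(2)$ act on $\mathbb H$ by $q\mapsto qh^{-1}$. The moment map of this action is $\frac14\bar qe_aq$. Define the hyperkähler quotient
$$X=\big\{(T^+,T^-,q)\in\mathcal D\times\mathcal D\times\mathbb H:\ T_a^+(1)+T_a^-(1)=\tfrac14\bar qe_aq\big\}\big/SU(2).$$
The action is free, so $X$ is a complete hyperkähler 8-manifold.

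Simultaneous conjugation on $\mathfrak g$ and on all copies of $\mathbb H$ induces an isometric $SO(3)$-action on $X$ that rotates the Kähler forms. Let $\xi_a$ be its generators. Then $\omega_3=\pm\mathcal L_{\xi_1}\omega_2$ is exact, and so are $\omega_1$ and $\omega_2$.

We extend the action to $O(3)$ by letting $-1$ exchange $T^+$ and $T^-$. The vector field $\mathcal Y=\sum I_a\xi_a$ is $O(3)$-invariant.

### An invariant arc

For $y\in\mathfrak g$ with $|y|\le\pi/2$, substitution shows that
$$T_0(y)=-y,\qquad T_a(y)=|y|\cot(|y|s)\,e_a+[y,e_a]$$
solves Nahm's equations. Thus
$$Q(y)=\Big[T(y),\,T(-y),\,\sqrt{8|y|\cot|y|}\Big]\in X$$
defines a continuous $O(3)$-equivariant map, which is smooth for $|y|<\pi/2$. Put $\gamma(p)=Q(pe_3)$ for $0\le p\le\pi/2$.

We claim that $\mathcal Y$ is tangent to this arc. At $T(0)$, the image of the derivative of $T\mapsto(T_a(1))$ contains the skew matrices, by the family $T(y)$. It also contains $\operatorname{diag}(1,1,-2)$, as one sees by differentiating the solutions
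$$\Big(0,\ \frac{p\,e_1}{\sin ps},\ \frac{p\,e_2}{\sin ps},\ p\cot(ps)\,e_3\Big)$$
with respect to $p^2$ at $0$. Counting dimensions, $T_{T(0)}\mathcal D\cong\mathbb R^3\oplus\operatorname{Sym}^2_0\mathbb R^3$ as an $SO(3)$-module.

The antidiagonal copy of this space is horizontal for the quotient and has dimension $8$. So it is all of $T_{Q(0)}X$, and $-1\in O(3)$ acts on it as $-1$. The stabilizer $O(2)$ of $e_3$ therefore fixes exactly one line in $T_{Q(0)}X$.

Consequently, the component of $X^{O(2)}$ containing $\gamma$ is one-dimensional. The invariant field $\mathcal Y$ is tangent to it, which proves the claim.

Along $\gamma$ we have $\xi_1=-p\,dQ(e_2)$, $\xi_2=p\,dQ(e_1)$ and $\xi_3=0$. In $\mathfrak g\otimes\mathbb H$,
$$dT(e_1)=-e_1+e_3j-e_2k,\qquad dT(e_2)=-e_2-e_3i+e_1k,$$
so $-i\,dT(e_2)+j\,dT(e_1)=-2e_3$. This lies in the $T_0$ slot, where $\partial_pT_0=-e_3$. Each copy of $\mathcal D$ thus contributes $2p$, and the factor $\mathbb H$ contributes zero, to
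$$\langle\mathcal Y,\gamma'\rangle=\omega_1(\xi_1,\gamma')+\omega_2(\xi_2,\gamma')=4p.$$
Hence $\mathcal Y=f(p)\gamma'(p)$ on $(0,\pi/2)$, with $f>0$. Near $0$ we have $f(p)\ge cp$ for some $c>0$.

The field $\mathcal Y$ vanishes at $\gamma(0)$ by $O(3)$-invariance. The isometry $q\mapsto-q$ preserves $\mathcal Y$ and commutes with $O(3)$. It fixes $\gamma(\pi/2)$ and no other point of the arc. It therefore reverses the tangent line at $\gamma(\pi/2)$, so $\mathcal Y$ vanishes there too.

It follows that $\dot p=f(p)$ has a solution $p:\mathbb R\to(0,\pi/2)$ that increases from $0$ to $\pi/2$ and decays exponentially at $-\infty$.

### The solutions

Define
$$u(x)=Q\big(p(\log|x|)\,x/|x|\big).$$
At $x=\rho e_3$ we have $\rho(\partial_1u,\partial_2u,\partial_3u)=(\xi_2,-\xi_1,\mathcal Y)$, and
$$I_1\xi_2-I_2\xi_1+I_3(I_1\xi_1+I_2\xi_2)=0.$$
By equivariance, $u$ is Fueter on $\mathbb R^3\setminus\{0\}$. Near $0$ we have $|du|\le C|x|^{c-1}$. So $du$ is integrable to a power greater than $3$, and $u$ is smooth on $\mathbb R^3$.

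The image of $u$ is precompact, and $|du|\le C/|x|$. Hence $u(k\,\cdot)$ converges, smoothly away from $0$ and strongly in $W^{1,2}_{\rm loc}$, to $Q(\frac\pi2x/|x|)$. This limit is nonconstant, because for $|y|=\pi/2$ the gauge-invariant functions $\langle T_a^+(1),T_b^+(1)\rangle$ equal $|y|^2\delta_{ab}-y_ay_b$. This proves part 1.

On the round $S^3$, let $\rho$ be the distance from a point. The equivariant map $Q$ induces a bundle map from the disc bundle of radius $\pi/2$ in $TS^3$ to $\operatorname{Fr}(S^3)\times_{SO(3)}X$. For $k\in\mathbb R$ put
$$u_k=Q\big(p(k+\log\sin\rho)\,\partial_\rho\big).$$
We have $\nabla_e\partial_\rho=\cot\rho\;e$ for $e\perp\partial_\rho$, and $\partial_\rho\log\sin\rho=\cot\rho$. So the computation above applies with $\cot\rho$ in place of $1/\rho$.

Each $u_k$ is therefore a Fueter section. It is smooth at both poles, and $|\nabla u_k|\le C|\cot\rho|$ uniformly in $k$. As $k\to\infty$, the $u_k$ converge strongly in $W^{1,2}$ to $Q(\frac\pi2\partial_\rho)$, which has a nonconstant tangent map at each pole. ∎
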